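\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{setup}{Setup}
\newtheorem{prob}{Problem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\begin{document}

\title{Convex bodies as collapsing limits of Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact subsets of Euclidean space, equipped with a probability measure of full support, are measured Gromov-Hausdorff limits of closed Ricci-flat manifolds of unrestricted dimension. They are exactly the convex sets with log-concave measures, and the approximating manifolds can be chosen simply connected, projective and of holonomy $SU$. More generally, the Hessian metric of every smooth optimal transport between log-concave measures on convex bodies is such a limit. In particular, real hyperbolic space is a pointed Gromov-Hausdorff limit of compact Calabi-Yau manifolds. Along the way we show that every compactly supported log-concave density is a limit of Duistermaat-Heckman measures of toric manifolds with nef anticanonical bundle.
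\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setups}
This paper concerns the inverse problem for collapsing Ricci-flat metrics: the limit is given, and the collapsing sequence is to be found. We first fix the terminology.

\begin{setup}\label{setup0}
A \emph{space} $(Z,d,\mu)$ is a compact metric space with a probability measure of full support. A closed connected Riemannian manifold is regarded as a space with its normalized volume. We write $(Z_j,d_j,\mu_j)\to(Z,d,\mu)$ if there are Borel $\epsilon_j$-isometries $F_j:Z_j\to Z$ with $\epsilon_j\to0$ and $(F_j)_*\mu_j\to\mu$ weakly. A \emph{Calabi-Yau manifold} is a simply connected projective manifold $X$ with a Ricci-flat K\"ahler metric of holonomy $SU(\dim X)$. We denote by $\mathcal C$ the class of all limits of sequences of Calabi-Yau manifolds, with no bound on their dimensions.
\end{setup}

This convergence is metrizable, so $\mathcal C$ is closed. Every limit of closed manifolds with $Ric\ge0$ satisfies the curvature condition $CD(0,\infty)$ of Lott-Villani and Sturm \cite{LV,St}. It is natural to ask how much more is implied by the equation $Ric=0$.

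\begin{prob}\label{prob}
Which spaces are limits of closed Ricci-flat manifolds? In particular, which domains in $\R^m$ occur, and with which measures?
\end{prob}

For the inequality $Ric\ge0$, warped products give many realizations of weighted limits, see Lott \cite{Lo}. For closed Ricci-flat manifolds the known limits are much more rigid. Flat manifolds collapse to flat orbifolds \cite{BDP}. Calabi-Yau fibrations collapse to twisted K\"ahler-Einstein metrics on their bases \cite{To,TWY,STZ,Sz}, and large complex structure limits lead to real Monge-Amp\`ere metrics \cite{KS}. Intervals arise from $K3$ surfaces \cite{HSVZ,HSZ,SZ2} and from degenerating hypersurfaces \cite{SZ1}, with special explicit densities. To our knowledge, it was not known whether a Euclidean disc, or an interval with a Gaussian weight, is a limit of closed Ricci-flat manifolds.

\subsection{Convex bodies}
Our first main result settles the second question of Problem \ref{prob}.

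\begin{thm}\label{thm1}
Let $Q\subset\R^m$ be compact, with the Euclidean distance, and let $\mu$ be a probability measure with support $Q$. The following are equivalent.
\begin{itemize}
\item[(1)] $(Q,\mu)$ is a limit of Calabi-Yau manifolds.
\item[(2)] $(Q,\mu)$ is a limit of closed manifolds with $Ric\ge0$.
\item[(3)] $Q$ is convex and $\mu$ is log-concave.
\end{itemize}
\end{thm}

The new implication is (3)$\Rightarrow$(1).

\begin{rem}
One cannot bound the dimension. If an interval with density $\rho$ is a limit of $N$-manifolds with $Ric\ge0$, then it satisfies $CD(0,N)$, so $\rho^{1/(N-1)}$ is concave. This fails for $\rho=e^{-x}$ and every $N$.
\end{rem}

\begin{cor}\label{cor1}
Let $Q$ be a convex body and $\mu$ a log-concave probability measure with support $Q$. Let $\lambda_i(Q,\mu)$ be the Neumann eigenvalues of the associated weighted Laplacian. For any $k$ and $\epsilon>0$ there is a Calabi-Yau manifold $X$ with $|\lambda_i(X)-\lambda_i(Q,\mu)|<\epsilon$ for all $i\le k$.
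\end{cor}

\subsection{Hessian metrics}
Theorem \ref{thm1} is the case $\phi=|x|^2/2$ of a result on curved limits.

\begin{setup}\label{setup1}
Let $Q\subset\R^m$ be a convex body, and let $\phi$ be smooth near $Q$ with $D^2\phi>0$. Let $d_\phi$ be the length distance on $Q$ of the metric $D^2\phi$. Let $\mu$ be a log-concave probability measure with support $Q$, and assume that $\nu:=(\nabla\phi)_*\mu$ is also log-concave.
\end{setup}

Kolesnikov \cite{Kol} proved that the Hessian metric of an optimal transport between log-concave measures has nonnegative Bakry-\'Emery curvature. Our second main result shows that these spaces are limits of Ricci-flat manifolds.

\begin{thm}\label{thm2}
Assume Setup \ref{setup1}. Then $(Q,d_\phi,\mu)\in\mathcal C$.
\end{thm}

\begin{cor}\label{cor2}
For every $m\ge2$, the real hyperbolic space $\mathbb H^m$ is a pointed Gromov-Hausdorff limit of compact Calabi-Yau manifolds.
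\end{cor}

\begin{rem}
The proof collapses twice. First we collapse toric manifolds with $Ric\ge0$ onto $Q$. The dictionary between convex functions and toric K\"ahler metrics has long been used in convexity, see \cite{Gr,Kl}. The difficulty here is that the manifolds must be smooth and have nef anticanonical bundle, whereas the toric variety of a general polytope has neither property. We achieve both by adding many dimensions (Proposition \ref{DH}). Then we collapse Calabi-Yau fibrations onto these toric manifolds, choosing the singular fibers so that the fiber integral of the volume form is close to a prescribed measure. The dimensions tend to infinity in both steps, so we need a convergence criterion which is independent of the dimension.
\end{rem}

\subsection{Organization of this paper}
Section \ref{facts} lists the known results that we use. Section \ref{general} contains the convergence criterion. In Section \ref{toricCY} we show that toric manifolds with $Ric\ge0$ belong to $\mathcal C$. Section \ref{proofs} constructs the toric manifolds and proves the main results.

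\section{Properties of heat flows, Calabi-Yau fibrations and toric manifolds}\label{facts}

\subsection{The heat flow}
\begin{prop}\label{heat}\cite{BGL,W}
Let $M$ be closed, with $Ric\ge0$, diameter at most $D$ and normalized volume. Let $P_t=e^{t\Delta}$, and let $p_t$ be its kernel. Then:
\begin{itemize}
\item[(1)] $|\nabla P_tu|\le P_t|\nabla u|$ and $\|P_tu-u\|_{L^2}\le\sqrt t\,\|\nabla u\|_{L^2}$;
\item[(2)] $p_t(z,\cdot)$ is bounded and Lipschitz, with constants depending only on $t$ and $D$.
\end{itemize}
\end{prop}
\begin{proof}
Item (1) consists of Bakry's gradient estimate and the spectral theorem. Integrating Wang's inequality $(P_tu(z))^2\le e^{D^2/2t}P_t(u^2)(w)$ in $w$ gives $p_t\le e^{D^2/t}$. The Lipschitz bound follows from $2t|\nabla P_tu|^2\le P_t(u^2)$ and $p_t(z,\cdot)=P_{t/2}\,p_{t/2}(z,\cdot)$.
\end{proof}

\subsection{Calabi-Yau fibrations}
\begin{prop}\label{TWY}\cite{To}, \cite[Theorem 1.3]{TWY}
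Let $f:X\to B$ be a surjective holomorphic map with connected fibers from a Calabi-Yau manifold $(X,\omega_X)$ to a compact K\"ahler manifold $(B,\omega)$, with $0<n=\dim B<\dim X$. Let $S$ be the set of critical values, $\mu_X$ the normalized Ricci-flat volume, and $\omega(t)$ the Ricci-flat metric in $[f^*\omega+t\omega_X]$. As $t\to0$, $\omega(t)\to f^*\omega_B$ locally uniformly on $X\setminus f^{-1}(S)$. Here $\omega_B=\omega+\ddbar\varphi$ has bounded potential, is a K\"ahler metric on $B\setminus S$, and $\omega_B^n$ is a constant multiple of $f_*\mu_X$.
\end{prop}

\begin{prop}\label{holder}\cite{Ko,DD}
On a fixed compact K\"ahler manifold $(B,\omega)$, the bounded $\omega$-plurisubharmonic solutions of $(\omega+\ddbar\varphi)^n=H\omega^n$ with $\sup\varphi=0$ and $\|H\|_{L^2}\le A$ form a bounded subset of $C^\gamma(B)$, for some $\gamma>0$.
\end{prop}

\subsection{Toric manifolds}\label{toric}
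We refer to \cite{CLS,Gr}. Let $\Pi\subset\R^n$ be a Delzant polytope, i.e. the primitive outer normals of the facets through each vertex form a basis of $\Z^n$. Let $B$ be its toric manifold. On the open orbit write $z_i=e^{\xi_i/2+\sqrt{-1}\theta_i}$. An invariant K\"ahler metric in the class of $\Pi$ has the form $\ddbar\Phi(\xi)$. The moment map $\nabla\Phi$ extends smoothly to $B$ and pushes the normalized volume to the uniform measure on $\Pi$. An invariant volume form $e^{-U(\xi)}d\xi d\theta$ has Ricci form $\ddbar U$.

Put $\Xi=\{a:\langle a,u\rangle\le1\text{ for all primitive outer facet normals }u\}$ and $\Theta=\bigwedge z_i\partial_{z_i}$. The sections $z^a\Theta^k$, $a\in k\Xi\cap\Z^n$, form a basis of $H^0(B,-kK_B)$. The bundle $-K_B$ is nef if and only if, for each vertex of $\Pi$, the linear function equal to $1$ on the normals at that vertex is at most $1$ on all normals. In that case $-K_B$ is globally generated and $\Xi$ is a lattice polytope. Moreover,
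\begin{equation}\label{U0}
U_0=\log\sum_{a\in\Xi\cap\Z^n}e^{\langle a,\xi\rangle}+\mathrm{const}
\end{equation}
is convex and defines a smooth positive volume form on $B$. We choose the constant so that $\int e^{-U_0}d\xi=1$.

We also need the theorem of Knudsen, Mumford and Waterman.

\begin{prop}\label{KMW}\cite[Chapter III, Theorem 4.1]{KKMS}
Let a polytope in $\R^m$ be subdivided into rational polytopes. Then there are $r\in\mathbb N$, a refining triangulation which is unimodular for the lattice $r^{-1}\Z^m$, and a continuous function $\psi_1$, whose restriction to each original cell is convex and has the simplices as its domains of linearity.
\end{prop}

\section{A general result on convergence in unbounded dimension}\label{general}

\begin{thm}\label{criterion}
Let $(Z,d,\mu)$ be a space, and let $\mathcal V\subset C(Z)$ satisfy $d(a,b)=\sup_{v\in\mathcal V}(v(a)-v(b))$. Let $M_j$ be closed manifolds with $Ric\ge0$, distance $d_j$ and normalized volume $\mu_j$. Let $K_j\subset M_j$ be compact and $F_j:K_j\to Z$ continuous. Assume the following.
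\begin{itemize}
\item[(a)] $\mu_j(M_j\setminus K_j)^{1/\dim M_j}\to0$ and $(F_j)_*(\mu_j|_{K_j})\to\mu$.
\item[(b)] $d_j(z,z')\le d(F_j(z),F_j(z'))+o(1)$ uniformly for $z,z'\in K_j$.
\item[(c)] For every $v\in\mathcal V$ there are $v_j\in C^\infty(M_j)$ with $\int_{M_j}|\nabla v_j|^2d\mu_j$ bounded and $\int_{K_j}|v_j-v\circ F_j|\,d\mu_j\to0$, such that for all continuous $\chi\ge0$ on $Z$,
\begin{equation}\label{c}
\limsup_{j\to\infty}\int_{K_j}(\chi\circ F_j)|\nabla v_j|\,d\mu_j\le\int_Z\chi\,d\mu .
\end{equation}
\end{itemize}
Then $M_j\to(Z,d,\mu)$.
\end{thm}

\begin{proof}
\emph{Step 1: $K_j$ is almost dense.} This is the volume comparison argument used near singular fibers in \cite[Section 4]{Zh}. By (b), the $d_j$-diameter of $K_j$ is at most some fixed $D_0$. Put $\eta_j=\mu_j(M_j\setminus K_j)$, and let $z$ have maximal distance $r_j$ from $K_j$. Suppose $r_j>0$. The open ball of radius $r_j$ about $z$ misses $K_j$, and the closed ball of radius $r_j+D_0$ contains $K_j$. The Bishop-Gromov inequality gives
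$$1-\eta_j\le\eta_j\,(1+D_0/r_j)^{\dim M_j}.$$
Hence $r_j\to0$ by (a), and the diameters of $M_j$ are bounded.

Extend $F_j$ to a Borel map on $M_j$, giving each point the value at some point of $K_j$ within distance $2r_j$. Then (b) holds on all of $M_j$, say with error $\epsilon_j\to0$, and $(F_j)_*\mu_j\to\mu$. By the Cauchy-Schwarz inequality, \eqref{c} holds with $M_j$ in place of $K_j$. Since $\mu$ has full support, $F_j(M_j)$ is $o(1)$-dense. It remains to bound $d_j$ from below.

\emph{Step 2: for fixed $v\in\mathcal V$ and $t>0$, $\limsup_j\|\nabla P_tv_j\|_\infty\le1$.} Let $z_j$ be a maximum point of $|\nabla P_tv_j|$, and put $k_j=p_t(z_j,\cdot)$. By Proposition \ref{heat}, the $k_j$ are bounded by some $C_t$ and are $C_t$-Lipschitz. Define
$$\chi_j(a)=\inf_{w\in M_j}\{k_j(w)+C_t\,d(a,F_j(w))\}.$$
These functions are nonnegative and $C_t$-Lipschitz, and (b) gives $k_j-C_t\epsilon_j\le\chi_j\circ F_j\le k_j$. Every subsequence therefore has a further subsequence along which $\chi_j\to\chi$ uniformly, and $\int\chi\,d\mu=\lim\int k_j\,d\mu_j=1$. Along it,
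$$|\nabla P_tv_j|(z_j)\le\int k_j|\nabla v_j|\,d\mu_j=\int(\chi\circ F_j)|\nabla v_j|\,d\mu_j+o(1)\le1+o(1).$$

\emph{Step 3: the lower bound.} By compactness of $Z$, it suffices to show that $\liminf d_j(z_j,z_j')\ge d(a,b)$ whenever $F_j(z_j)\to a$ and $F_j(z_j')\to b$ along a subsequence. Fix $v\in\mathcal V$ and $\delta>0$. By (c) and Proposition \ref{heat}(1),
$$\limsup_j\int_{K_j}|P_tv_j-v\circ F_j|\,d\mu_j\le C\sqrt t .$$
The balls $B_\delta(a)$ and $B_\delta(b)$ have positive measure. So, for a small fixed $t$ and all large $j$, there are $w_j\in F_j^{-1}(B_\delta(a))$ and $w_j'\in F_j^{-1}(B_\delta(b))$ at which $|P_tv_j-v\circ F_j|\le\delta$. Using that $v$ is $1$-Lipschitz, then Step 2, and then (b), we obtain
$$v(a)-v(b)\le d_j(w_j,w_j')+4\delta+o(1)\le d_j(z_j,z_j')+6\delta+o(1).$$
Let $\delta\to0$ and take the supremum over $v$. This proves Theorem \ref{criterion}.
\end{proof}

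\section{Toric manifolds as limits of Calabi-Yau manifolds}\label{toricCY}

\begin{prop}\label{toriclimit}
Let $B$ be a projective toric manifold with an invariant K\"ahler metric $\omega$ such that $Ric(\omega)\ge0$. Then $(B,\omega)\in\mathcal C$.
\end{prop}

Let $n=\dim B$, and let $\beta=e^{-U}d\xi d\theta$ be the normalized volume of $\omega$. The bundle $-K_B$ is nef, $U$ is convex, and $U-\max_{a\in\Xi}\langle a,\cdot\rangle$ is bounded. We equip $-K_B$ with the Hermitian metric $|\Theta|^2=e^{-U}$. The proof occupies the next three subsections.

\subsection{The discriminant}
The following is a case of the equidistribution of zeros of random sections \cite{ShZ}. We include a proof, since our metric is only semipositive.

\begin{lem}\label{sections}
There are $\sigma_k\in H^0(B,-kK_B)$ with smooth zero divisors $S_k$ such that the functions $G_k=-\frac1k\log|\sigma_k|^2$ satisfy $G_k\to0$ in $L^1(\beta)$ and $e^{G_k}\to1$ in $L^2(\beta)$.
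\end{lem}
\begin{proof}
The Legendre transform $U^*$ is bounded on $\Xi$ and continuous in its interior, and $U(\xi)=\sup_{a\in\mathrm{int}\,\Xi}(\langle a,\xi\rangle-U^*(a))$. Put
$$b_k=\sum_{a\in k\Xi\cap\Z^n}e^{\langle a,\xi\rangle-kU^*(a/k)-kU(\xi)}.$$
There are $O(k^n)$ terms, each at most $1$, and the vertices of $k\Xi$ give $b_k\ge e^{-Ck}$. The formula for $U$ then shows that $\frac1k\log b_k\to0$ pointwise and boundedly.

Let $\sigma=\sum c_ae^{-kU^*(a/k)/2}z^a\Theta^k$, with independent standard complex Gaussians $c_a$. At each point of the open orbit, $Y=|\sigma|^2/b_k$ is exponentially distributed with mean $1$. Thus $Y^{1/2}+Y^{-1/2}$ has expectation $\Gamma(3/2)+\Gamma(1/2)<3$. By Bertini's theorem, the zero divisor is almost surely smooth. So we can choose $\sigma_k$ with smooth divisor and $\int(Y^{1/2}+Y^{-1/2})\,d\beta\le3$. Since $G_k=-\frac1k\log b_k-\frac1k\log Y$, we get $G_k\to0$ in $L^1$. For $k\ge8$ we also have $e^{4G_k}\le C(1+Y^{-1/2})$. Hence $e^{G_k}$ is bounded in $L^4$, and the second assertion follows.
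\end{proof}

\subsection{The fibration and its fiber integral}
Take $k\ge4$. Let $\mathbb P\to B$ be the bundle of lines in $K_B\oplus\mathcal O^{\oplus(k-1)}$, with fiber coordinates $x_0\in K_B$ and $x_1,\dots,x_{k-1}\in\mathbb C$. Define
$$X_k=\{\sigma_kx_0^k+x_1^k+\dots+x_{k-1}^k=0\}\subset\mathbb P,$$
and let $f:X_k\to B$ be the projection. Its fibers are connected, and they are smooth outside $S_k$.

\begin{lem}\label{fibration}
$X_k$ is a Calabi-Yau manifold. Its normalized volume $\mu_k$ satisfies $f_*\mu_k=c_ke^{G_k}\beta$, with constants $c_k\to1$.
\end{lem}
\begin{proof}
Where some $x_i$ with $i\ge1$ is nonzero, $X_k$ is smooth and $f$ is a submersion. At the remaining points $x_0\ne0$, $\sigma_k=0$ and $d\sigma_k\neq0$, so $X_k$ is smooth there too. Since $K_{\mathbb P}=\mathcal O(-k)$, the canonical bundle of $X_k$ is trivial. As $\mathbb P$ is rational, the sequence $0\to K_{\mathbb P}\to\mathcal O_{\mathbb P}\to\mathcal O_{X_k}\to0$ gives $H^p(X_k,\mathcal O)=0$ for $0<p<\dim X_k$.

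Over $B\setminus S_k$, the map $f$ is a fiber bundle whose fiber is the Fermat hypersurface $Y_k\subset\mathbb P^{k-1}$, which is simply connected. So $\pi_1(f^{-1}(B\setminus S_k))=\pi_1(B\setminus S_k)$, and this group is normally generated by meridians of $S_k$. The meridians bound discs in $X_k$, because $f$ has local sections near every point of $B$. Hence $X_k$ is simply connected. By the decomposition theorem \cite{Be}, its Ricci-flat K\"ahler metrics have holonomy $SU(\dim X_k)$.

In local coordinates $b$ on $B\setminus S_k$, write $db=db_1\wedge\dots\wedge db_n$, $x_0=y\,db$ and $\sigma_k=s(b)\,db^{-k}$. The substitution $y_0=s^{1/k}y$ identifies $X_k$, locally over the base, with a product with $Y_k$. It turns the residue volume form into $s^{-1/k}db\wedge\Omega_{Y_k}$. Therefore $f_*\mu_k$ is a constant multiple of $|s|^{-2/k}|db|^2$, that is, of $e^{G_k}\beta$. Lemma \ref{sections} gives $c_k\to1$.
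\end{proof}

\subsection{Gromov-Hausdorff convergence}
Let $\omega_k=\omega+\ddbar\varphi_k$ be the limit metric given by Proposition \ref{TWY}, so that $\omega_k^n=c_ke^{G_k}\omega^n$. Let $\tilde d_k$ be its length distance on $B\setminus S_k$, and let $\alpha_1\ge\dots\ge\alpha_n$ be its eigenvalues with respect to $\omega$.

\begin{lem}\label{base}
As $k\to\infty$, each $\alpha_i\to1$ in $L^1(\beta)$, and $\tilde d_k\le d_\omega+o(1)$ uniformly on $B\setminus S_k$.
\end{lem}
\begin{proof}
We have $\int\sum\alpha_i\,d\beta\le n$ for cohomological reasons, and $\int\sum\log\alpha_i\,d\beta=\log c_k+\int G_k\,d\beta\to0$. So the nonnegative functions $\alpha_i-1-\log\alpha_i$ tend to $0$ in $L^1$. This gives the first assertion.

For the second we use an argument of Y.~Li \cite{Li}. By Proposition \ref{holder}, the normalized $\varphi_k$ are bounded in $C^\gamma$. Integration by parts against a cutoff function gives
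$$\int_{B_r}\mathrm{tr}_\omega\omega_k\,d\beta\le Cr^{2n-2+\gamma}$$
on all small balls. Take any $a_k\in B\setminus S_k$ and put $u_k=\min\{\tilde d_k(a_k,\cdot),\mathrm{diam}_\omega B+1\}$. This function is locally Lipschitz off $S_k$, with $|\nabla u_k|_\omega^2\le\alpha_1$. Since $S_k$ has real codimension two, $u_k\in W^{1,2}(B)$. By Morrey's lemma, the $u_k$ are bounded in $C^{\gamma/2}$.

Along a subsequence, $a_k\to a$ and $u_k\to u$ uniformly and weakly in $W^{1,2}$. Since $\alpha_1\to1$ in $L^1$, we have $|\nabla u|\le1$ almost everywhere. Also $u(a)=0$, so $u\le d_\omega(a,\cdot)$. In particular the truncation is inactive for large $k$. The points $a_k$ were arbitrary, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{toriclimit}]
Fix $k$ and a Ricci-flat metric $\omega_X$ on $X_k$. Let $K_k$ be the preimage of a compact subset of $B\setminus S_k$, so large that $\mu_k(X_k\setminus K_k)\le k^{-2\dim X_k}$. For small $t$, the metric $\omega(t)$ of Proposition \ref{TWY} has the following properties:
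\begin{itemize}
\item[(i)] $d_{\omega(t)}(z,z')\le\tilde d_k(f(z),f(z'))+1/k$ for $z,z'\in K_k$;
\item[(ii)] $\omega(t)\le(1+1/k)f^*\omega_k$ on the $\omega_X$-orthogonal complement of $\ker df$, over $K_k$;
\item[(iii)] $\int\mathrm{tr}_{\omega(t)}f^*\omega\,d\mu_k\le n+1/k$.
\end{itemize}
Item (ii) follows directly from the local uniform convergence. For (i), lift an almost minimizing path in $B\setminus S_k$, and complete it by a path in the connected fiber. This proves the bound for each pair of points. It is uniform because $\omega(t)\le C\omega_X$ near $K_k$. For (iii), let $V(t)$ be the volume of $\omega(t)$. It is a polynomial vanishing to order $\dim X_k-n$ at $t=0$, and the integral equals $\dim X_k-tV'/V$, which tends to $n$.

Fix such a $t=t_k$. We apply Theorem \ref{criterion} with $F_k=f$. Condition (a) follows from Lemmas \ref{sections} and \ref{fibration}. Condition (b) follows from (i) and Lemma \ref{base}.

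For (c), let $\mathcal V$ consist of the smooth $v$ with $|\nabla v|_\omega\le1$, and put $v_k=v\circ f$. Let $\kappa_1\ge\dots\ge\kappa_n$ be the $n$ largest eigenvalues of $f^*\omega$ with respect to $\omega(t_k)$; the others vanish. By (ii), $\kappa_n\ge((1+1/k)\alpha_1)^{-1}$ on $K_k$. Since $\alpha_1\to1$ in measure and $e^{G_k}$ is bounded in $L^2$, we get $\int(1-\kappa_i)_+\,d\mu_k\to0$ for every $i$. Together with (iii), this gives $\int|\kappa_i-1|\,d\mu_k\to0$. As $|\nabla v_k|^2\le\kappa_1$, condition (c) holds, and the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{proofs}

\subsection{Duistermaat-Heckman measures}
It is classical that a density $e^{-V}$ is approximated by the marginals $(1-V/N)^N$ of convex bodies in higher dimensions. We need these bodies to be of a very special kind.

\begin{prop}\label{DH}
Let $\nu$ be a log-concave probability density supported in $[-R,R]^m$. There are Delzant polytopes $\Pi_j\subset[-R-1,R+1]^m\times\R^{N_j}$ whose toric manifolds have nef anticanonical bundle, such that the projections $\nu_j$ to $\R^m$ of their uniform probability measures converge weakly to $\nu$.
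\end{prop}

\begin{proof}
Write the density as $e^{-W}$, with $W$ convex and lower semicontinuous. The Legendre transform $W^*$ is finite, and its subgradients lie in $[-R,R]^m$. For $\Lambda\in\mathbb N$ put $C_\Lambda=[-\Lambda,\Lambda]^m$. As $\Lambda\to\infty$,
$$W_\Lambda(p):=\max_{a\in C_\Lambda}(\langle a,p\rangle-W^*(a))\nearrow W(p).$$

Fix $\Lambda$. Approximate $W^*$ on $C_\Lambda$ by a maximum $\psi_0$ of finitely many rational affine functions, with slopes in $(-R-1,R+1)^m$. Apply Proposition \ref{KMW} to the domains of linearity of $\psi_0$, and put $\psi=\psi_0+\epsilon\psi_1$ with $\epsilon$ small. Then $\psi$ is convex, and its domains of linearity form a triangulation of $C_\Lambda$ which is unimodular for $r^{-1}\Z^m$. We can arrange that its slopes lie in $(-R-1,R+1)^m$ and that $|\psi-W^*|\le1/\Lambda$. The function
$$V(p)=\max_{a\in C_\Lambda}(\langle a,p\rangle-\psi(a))$$
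then satisfies $|V-W_\Lambda|\le1/\Lambda$.

Put $c=r\Lambda$ and $A=[-c,c]^m\cap\Z^m$. Take an integer $N\ge mc$ exceeding the maximum of $V$ on $[-R-1,R+1]^m$, and define
$$\Pi=\Big\{(p,q)\in\R^m\times\R^N:\ |p_i|\le R+1,\ q_l\ge0,\ \sum_lq_l\le r(N-V(p))\Big\}.$$
The projection of its uniform measure has density proportional to $(1-V/N)^N$ on the cube. Letting first $N\to\infty$ and then $\Lambda\to\infty$, these projections converge to $\nu$ by dominated convergence. It remains to show that $\Pi$ is Delzant and that $-K$ is nef.

Let $e_i$ and $f_l$ be the standard bases of $\Z^m$ and $\Z^N$, and put $\mathbf1=\sum f_l$. The last condition defining $\Pi$ is the system
$$\langle a,p\rangle+\sum q_l\le rN+r\psi(a/r),\qquad a\in A.$$
So the outer normals are among $\pm e_i$, $-f_l$ and $(a,\mathbf1)$ with $a\in A$. If $(p,q)$ is a vertex of $\Pi$, then $q$ is a vertex of the simplex lying over $p$. Let $I$ be the set of $i$ with $|p_i|=R+1$, and let $s_i$ be the sign of $p_i$ for $i\in I$. There are two cases.

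\emph{Case 1: $q=0$.} Then $I=\{1,\dots,m\}$. The active normals are the $s_ie_i$ and all the $-f_l$, and they form a basis. The linear function equal to $1$ on them is $\sum s_ip_i-\sum q_l$. It is at most $1$ on $\pm e_i$, and on $(a,\mathbf1)$ it is at most $mc-N\le0$.

\emph{Case 2: $q=r(N-V(p))f_l$.} The maximizers of $\langle a,p\rangle-\psi(a)$ form a simplex of the triangulation. Let $T\subset A$ be its vertex set, multiplied by $r$. The bound on the slopes of $\psi$ shows that $T$ lies in the face $\{a_i=s_ic,\ i\in I\}$ of $[-c,c]^m$. The active normals are
$$s_ie_i\ \ (i\in I),\qquad -f_{l'}\ \ (l'\ne l),\qquad (a,\mathbf1)\ \ (a\in T).$$
They span $\R^{m+N}$, so $T$ is a full-dimensional simplex of that face. It is unimodular, and therefore these normals form a basis of $\Z^{m+N}$. The linear function equal to $1$ on them is
$$\sum_{i\in I}s_ip_i-\sum_{l'\neq l}q_{l'}+(N-c|I|)\,q_l .$$
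It is at most $1$ on $\pm e_i$. On $-f_l$ it equals $c|I|-N\le0$. On any $(a,\mathbf1)$ it equals $1+\sum_{i\in I}(s_ia_i-c)\le1$.

By the criteria of subsection \ref{toric}, Proposition \ref{DH} follows.
\end{proof}

\subsection{Toric metrics with nonnegative Ricci curvature}
Assume Setup \ref{setup1}. Apply Proposition \ref{DH} to $\nu$, and let $B_j$ be the toric manifold of $\Pi_j$. Put $n_j=m+N_j$ and $D_j=\max_{y\in\Pi_j}|y|$. We regard $\R^m$ as $\R^m\times\{0\}\subset\R^{n_j}$. With $U_0$ as in \eqref{U0} and $L>0$, define
\begin{equation}\label{mix}
e^{-U(\xi)}=\int_Qe^{-U_0(\xi-Lx)}\,d\mu(x).
\end{equation}
This is an average, over a compact set, of translates of a smooth positive volume form on $B_j$. It is therefore a smooth positive volume form. By Pr\'ekopa's theorem \cite{Pr}, $U$ is convex. Yau's theorem \cite{Y} gives an invariant K\"ahler metric $\ddbar\Phi$ in the class of $\Pi_j$ with this normalized volume form, and its Ricci curvature is nonnegative. A constant multiple of it is
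$$g_j=L^{-1}\sum\Phi_{il}\,(d\xi_id\xi_l+4\,d\theta_id\theta_l).$$
By \eqref{mix}, under the normalized volume $\mu_j$ of $g_j$ we may write
\begin{equation}\label{random}
\xi=Lx+\zeta,\qquad x\sim\mu,\quad\zeta\sim e^{-U_0},\quad x\text{ and }\zeta\text{ independent}.
\end{equation}

Choose $\rho_j\geq1$ so that the event $|\zeta|>\rho_j$ has probability at most $j^{-2n_j}$. Then choose $L=L_j$ so large that
\begin{equation}\label{L}
n_j^2(1+D_j)\rho_j/L_j\le1/j .
\end{equation}
Let $K_j$ be the set of points of the open orbit with $\mathrm{dist}(\xi,L_jQ)\le\rho_j$. On $K_j$, let $F_j$ be the point of $Q$ nearest to $\xi/L_j$. In \eqref{random}, if $|\zeta|\le\rho_j$, then the point lies in $K_j$ and $|F_j-x|\le1/j$. Thus condition (a) of Theorem \ref{criterion} holds.

For $\zeta\in\R^{n_j}$, define a convex function on $\R^m$ by
$$\phi_{j,\zeta}(x)=L_j^{-1}\Phi(L_jx+\zeta).$$
Its gradient is given by the first $m$ components $p$ of the moment map. So the gradient lies in $[-R-1,R+1]^m$, and under \eqref{random} the law of $\nabla\phi_{j,\zeta}(x)$ is $\nu_j$.

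\begin{lem}\label{transport}
For every sequence $\zeta_j$ with $|\zeta_j|\le\rho_j$, we have $\nabla\phi_{j,\zeta_j}\to\nabla\phi$ locally uniformly in $\mathrm{int}\,Q$. Moreover, $D^2\phi_{j,\zeta_j}\to D^2\phi$ weakly as measures there.
\end{lem}
\begin{proof}
Normalize $\Phi(0)=0$. Along a subsequence, $\phi_{j,0}$ converges locally uniformly to a convex function $\phi_\infty$. By \eqref{L}, $|\phi_{j,\zeta}-\phi_{j,0}|\le1/j$ whenever $|\zeta|\le\rho_j$. So for every admissible sequence $\zeta_j$, the gradients $\nabla\phi_{j,\zeta_j}$ converge almost everywhere to $\nabla\phi_\infty$. Hence
$$\sup_{|\zeta|\le\rho_j}\|\nabla\phi_{j,\zeta}-\nabla\phi_\infty\|_{L^1(\mu)}\to0,$$
and $(\nabla\phi_\infty)_*\mu=\lim\nu_j=\nu$. By uniqueness of monotone transport maps \cite{Mc}, $\phi_\infty-\phi$ is constant on $Q$. Both assertions now follow from the convergence of convex functions to a smooth limit.
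\end{proof}

\begin{lem}\label{upper}
Condition (b) of Theorem \ref{criterion} holds with $d=d_\phi$.
\end{lem}
\begin{proof}
Applying the Cauchy-Schwarz inequality along a straight segment, as in \cite{Kol}, gives
\begin{equation}\label{segment}
d_j((\xi,\theta),(\xi',\theta))^2\le L_j^{-1}\langle\xi-\xi',\nabla\Phi(\xi)-\nabla\Phi(\xi')\rangle\le2D_j|\xi-\xi'|/L_j .
\end{equation}
For $x\in Q$, let $\iota_j(x)$ be the point with coordinates $(L_jx,0)$. By the divergence theorem, the mean of $\sum_i\Phi_{ii}$ over a unit ball is at most $n_jD_j$. So within distance $1$ of $L_jx$ there is a point $\xi'$ whose torus orbit has diameter at most $2\pi n_j(D_j/L_j)^{1/2}$. Given $z\in K_j$, take $x=F_j(z)$. Go from $z$ to this orbit, then along it, and then to $\iota_j(x)$. By \eqref{segment} and \eqref{L},
$$d_j(z,\iota_j(F_j(z)))\le Cj^{-1/2}.$$

It remains to treat points of $\iota_j(Q)$. The first inequality in \eqref{segment} gives
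$$d_j(\iota_j(x),\iota_j(x'))^2\le\langle x-x',\nabla\phi_{j,0}(x)-\nabla\phi_{j,0}(x')\rangle\le C|x-x'|,$$
with $C$ independent of $j$. Apply the first of these bounds to the steps of a fine subdivision of a smooth path in $\mathrm{int}\,Q$. By Lemma \ref{transport}, the sum of the resulting bounds converges to a sum approximating the $D^2\phi$-length of the path. Hence $\limsup d_j(\iota_j(x),\iota_j(x'))\le d_\phi(x,x')$ for interior points. The second bound gives equicontinuity, so this holds uniformly on $Q$.
\end{proof}

\begin{lem}\label{lower}
Condition (c) of Theorem \ref{criterion} holds with $d=d_\phi$.
\end{lem}
\begin{proof}
Let $\mathcal V$ consist of the functions $u\circ\nabla\phi$, where $u\in C_c^\infty(\R^m)$ satisfies
\begin{equation}\label{unit}
\sum\phi_{il}\,u_i(\nabla\phi)\,u_l(\nabla\phi)\le1\quad\text{on }Q.
\end{equation}
The left side is the squared gradient of $u\circ\nabla\phi$ in the metric $D^2\phi$. The set $\nabla\phi(Q)$ is the support of $\nu$, so it is convex. We can thus regard a distance function $d_\phi(a,\cdot)$ as a function on it, compose with a slight contraction towards an interior point, mollify, and multiply by a constant slightly less than $1$. This shows that the distance functions are uniform limits of elements of $\mathcal V$. So $\mathcal V$ computes $d_\phi$.

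For such a $u$, put $v_j=u(p)$, a smooth function on $B_j$. In the variables \eqref{random},
\begin{equation}\label{grad}
v_j=u(\nabla\phi_{j,\zeta}(x)),\qquad|\nabla v_j|_{g_j}^2=\sum_{i,l\le m}(\phi_{j,\zeta})_{il}\,u_i(\nabla\phi_{j,\zeta})\,u_l(\nabla\phi_{j,\zeta}).
\end{equation}
Lemma \ref{transport} gives $\int_{K_j}|v_j-u(\nabla\phi(F_j))|\,d\mu_j\to0$. The density of $\mu$ is bounded, and so is $\nabla\phi_{j,\zeta}$. The divergence theorem on $Q$ therefore gives
\begin{equation}\label{energy}
\int_Q|\nabla v_j|^2\,d\mu(x)\le C\int_Q\Delta\phi_{j,\zeta}\,dx\le C'
\end{equation}
for all $j$ and $\zeta$. In particular $\int|\nabla v_j|^2d\mu_j\le C'$.

Let $\chi\ge0$ be continuous with compact support in $\mathrm{int}\,Q$. By \eqref{energy}, in the integral of $(\chi\circ F_j)|\nabla v_j|^2$ we may discard the event $|\zeta|>\rho_j$ and replace $\chi\circ F_j$ by $\chi(x)$, with error $o(1)$. The density of $\mu$ is continuous in $\mathrm{int}\,Q$. So Lemma \ref{transport}, \eqref{grad} and \eqref{unit} give
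$$\lim_j\int_{K_j}(\chi\circ F_j)|\nabla v_j|^2\,d\mu_j=\int_Q\chi\sum\phi_{il}\,u_i(\nabla\phi)\,u_l(\nabla\phi)\,d\mu\le\int_Q\chi\,d\mu .$$
The Cauchy-Schwarz inequality yields \eqref{c} for this $\chi$. A general $\chi\ge0$ is the sum of such a function and a nonnegative continuous $\chi'$ with arbitrarily small $L^2(\mu)$-norm. In the limit, $\chi'$ contributes at most $\sqrt{C'}\,\|\chi'\|_{L^2(\mu)}$ to the left side of \eqref{c}. This proves the lemma.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemmas \ref{upper} and \ref{lower} and Theorem \ref{criterion}, $(B_j,g_j)\to(Q,d_\phi,\mu)$. Each $(B_j,g_j)$ lies in $\mathcal C$ by Proposition \ref{toriclimit}, and $\mathcal C$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Clearly (1) implies (2). Assume (2). Then $Q$ is a geodesic space, so it is convex. By the stability of $CD(0,\infty)$ \cite{LV,St}, the entropy relative to $\mu$ is convex along some Wasserstein geodesic between any two measures on $Q$. This implies that $\mu$ is log-concave \cite[Theorem 9.4.11]{AGS}.

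Assume (3). If $Q$ is a point, we shrink a fixed Calabi-Yau manifold. Otherwise we replace $\R^m$ by the affine hull of $Q$, on which $\mu$ has a log-concave density. Then Theorem \ref{thm2} applies with $\phi=|x|^2/2$ and $\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Eigenvalues are continuous along convergent sequences of $RCD(0,\infty)$ spaces of bounded diameter, with no restriction on the dimension \cite[Section 7]{GMS}. So the assertion follows from Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Write $x=(x',x_m)$ and $w=x_m-|x'|^2$. On $\{w>0\}$ put $\phi=-\log w$. Then
$$D^2\phi=\frac{dw^2}{w^2}+\frac{2|dx'|^2}{w},\qquad\det D^2\phi=2^{m-1}w^{-(m+1)}.$$
The substitution $w=y^2$ shows that this is the complete hyperbolic metric of curvature $-1/4$. For $0<a<b$, let $Q=\{w\ge a,\ x_m\le b\}$, which is a convex body. Let $\mu$ be proportional to $e^{-A/w^2}dx$ on $Q$, with $A>0$. It is log-concave because $w$ is concave.

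Write $\nabla\phi=(p',-s)$, so that $s=1/w$ and $p'=2x'/w$. Then
$$\nabla\phi(Q)=\{0<s\le1/a,\ 1+|p'|^2/(4s)\le bs\}$$
is convex, and $s\ge1/b$ on it. The density of $\nu$ is proportional to $s^{-(m+1)}e^{-As^2}$, which is log-concave there if $2A\ge(m+1)b^2$. By Theorem \ref{thm2}, $(Q,d_\phi,\mu)\in\mathcal C$. As $a\to0$ and $b\to\infty$, the sets $Q$ exhaust the hyperbolic space, and $d_\phi$ eventually agrees with the hyperbolic distance on any fixed ball. A diagonal sequence and a rescaling finish the proof.
\end{proof}

We close with a comment on the scope of the method.

\begin{rem}
Every Hessian metric occurs locally. Near a point $x_0$, the function $|x-x_0|^2$ is strongly convex both in the coordinates $x$ and in the coordinates $\nabla\phi$. So a small ball about $x_0$, with the weight $e^{-A|x-x_0|^2}$ for large $A$, satisfies Setup \ref{setup1}. On the other hand, we do not answer the first question of Problem \ref{prob} in general. We also do not determine which convex bodies are limits of closed Ricci-flat manifolds of bounded dimension.
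\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{Be} A. Beauville, Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983).
\bibitem{BDP} R. Bettiol, A. Derdzinski and P. Piccione, Teichm\"uller theory and collapse of flat manifolds, Ann. Mat. Pura Appl. 197 (2018).
\bibitem{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Amer. Math. Soc., 2011.
\bibitem{DD} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, H\"older continuous solutions to Monge-Amp\`ere equations, J. Eur. Math. Soc. 16 (2014).
\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows, Proc. London Math. Soc. 111 (2015).
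\bibitem{Gr} M. Gromov, Convex sets and K\"ahler manifolds, in \emph{Advances in differential geometry and topology}, World Scientific, 1990.
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface, J. Amer. Math. Soc. 35 (2022).
\bibitem{HSZ} S. Honda, S. Sun and R. Zhang, A note on the collapsing geometry of hyperk\"ahler four manifolds, Sci. China Math. 62 (2019).
\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem{Kl} B. Klartag, Poincar\'e inequalities and moment maps, Ann. Fac. Sci. Toulouse Math. 22 (2013).
\bibitem{Kol} A. Kolesnikov, Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{Ko} S. Ko\l odziej, H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds, Math. Ann. 342 (2008).
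\bibitem{KS} M. Kontsevich and Y. Soibelman, Affine structures and non-archimedean analytic spaces, arXiv:math/0406564.
\bibitem{Li} Y. Li, On collapsing Calabi-Yau fibrations, J. Differential Geom. 117 (2021).
\bibitem{Lo} J. Lott, Some geometric properties of the Bakry-\'Emery-Ricci tensor, Comment. Math. Helv. 78 (2003).
\bibitem{LV} J. Lott and C. Villani, Ricci curvature for metric-measure spaces via optimal transport, Ann. of Math. 169 (2009).
\bibitem{Mc} R. McCann, Existence and uniqueness of monotone measure-preserving maps, Duke Math. J. 80 (1995).
\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973).
\bibitem{ShZ} B. Shiffman and S. Zelditch, Distribution of zeros of random and quantum chaotic sections of positive line bundles, Comm. Math. Phys. 200 (1999).
\bibitem{STZ} J. Song, G. Tian and Z. Zhang, Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow, arXiv:1904.08345.
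\bibitem{St} K.-T. Sturm, On the geometry of metric measure spaces I, II, Acta Math. 196 (2006).
\bibitem{SZ1} S. Sun and R. Zhang, Complex structure degenerations and collapsing of Calabi-Yau metrics, arXiv:1906.03368.
\bibitem{SZ2} S. Sun and R. Zhang, Collapsing geometry of hyperk\"ahler 4-manifolds and applications, arXiv:2108.12991.
\bibitem{Sz} G. Sz\'ekelyhidi, Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations, arXiv:2505.14939.
\bibitem{To} V. Tosatti, Adiabatic limits of Ricci-flat K\"ahler metrics, J. Differential Geom. 84 (2010).
\bibitem{TWY} V. Tosatti, B. Weinkove and X. Yang, The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits, Amer. J. Math. 140 (2018).
\bibitem{W} F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, Probab. Theory Related Fields 109 (1997).
\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).
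\bibitem{Zh} Y. Zhang, Collapsing limits of the K\"ahler-Ricci flow and the continuity method, Math. Ann. 374 (2019).
\end{thebibliography}

\end{document}
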